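# Symplectic structures on exotic nilmanifolds and exotic flat manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension at least 44 we construct closed symplectic manifolds which are homeomorphic, but not diffeomorphic, to a nilmanifold or to a flat Kähler manifold. In the flat case the examples are free quotients of a linear symplectic torus by a finite group of symplectomorphisms, and they admit no Kähler structure. The corresponding existence question for exotic tori themselves is not settled here.

## 1. Introduction

Benson and Gordon [3] proved that a nilmanifold with a Kähler structure is a torus, and raised the question of Kähler structures on exotic tori. There are none: a compact Kähler manifold homotopy equivalent to a torus is biholomorphic to a complex torus (see [2]).

Hajduk and Tralle [13, 14] asked the symplectic version of the question and proposed a way to produce examples. A diffeomorphism of $\mathbb T^{2n}$ supported in a disc gives a torus bundle over $\mathbb T^2$ which is topologically trivial, but whose total space can be exotic. If such a bundle is symplectic, Thurston's construction puts a symplectic form on the total space. It is natural to allow other bases and to ask the following.

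**Problem 1.** Is there a symplectic structure on an exotic torus or, more generally, on an exotic nilmanifold or an exotic flat manifold?

**Problem 2.** Can a symplectic fibration, whose fiber is the standard symplectic torus, be topologically trivial and have an exotic total space?

The difficulty is to realize exotic smooth phenomena by symplectomorphisms of the *standard* form. The paper [13] concerns obstructions to this. Lou and Zhang [18] showed that no nontrivial homotopy class of diffeomorphisms of $D^4$ is realized by symplectomorphisms of a linear $\mathbb T^4$. Casals, Keating and Smith [6] realized exotic diffeomorphisms of discs by symplectomorphisms, but for a nonstandard form. Dimitroglou Rizell and Evans [9] used diffeomorphisms of spheres to find nontrivial families of symplectomorphisms of cotangent bundles.

We answer Problem 2 affirmatively, and we solve Problem 1 for nilmanifolds and for flat manifolds. **We do not obtain a symplectic exotic torus:** our construction needs torsion in homology.

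Write $P^k=S^{k-1}\cup_7e^k$ for the Moore space, $i:S^{k-1}\to P^k$ for the inclusion and $q:P^k\to S^k$ for the collapse. Let $\Theta_k=\pi_k(Top/O)$, $k\ge5$, be the group of homotopy $k$-spheres. A bundle over a based complex $K$ with structure group $\operatorname{Diff}_c(\mathbb R^m)$ has a smoothing class in $[K\wedge S^m,Top/O]$ (see 2.1). Our basic construction is in contact geometry.

**Theorem 1.** *There is a bundle over $P^8$, whose structure group is the group of compactly supported contactomorphisms of the standard $\mathbb R^{35}$, with smoothing class*
$$P^{43}\xrightarrow{\ q\ }S^{43}\xrightarrow{\ \gamma\ }Top/O,$$
*where $\gamma$ generates the $7$-primary part $\mathbb Z/49$ of $\Theta_{43}$.*

Regluing a Darboux ball by the clutching function of this bundle gives the next result.

**Theorem 2.** *Let $B$ be a closed connected symplectic $8$-manifold such that $H_1(B;\mathbb Z)$ has a direct summand $\mathbb Z/7$. There is a symplectic fibration $X\to B$ with fiber $(\mathbb T^{36},\omega_0)$ and a fiber preserving homeomorphism $X\to B\times\mathbb T^{36}$, such that the smooth structure of $X$ is not concordant to the product structure. The manifold $X$ is symplectic.*

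From this we derive the main result.

**Theorem 3.** *Let $m\ge44$ be even.*

*(i) There is a closed symplectic $m$-manifold which is homeomorphic, but not diffeomorphic, to a nilmanifold.*

*(ii) There is a closed symplectic $m$-manifold $X$ which is homeomorphic, but not diffeomorphic, to a flat Kähler manifold. It admits no Kähler structure, and it has a finite regular cover which is symplectomorphic to $\mathbb T^m$ with a translation invariant form.*

Thus the holomorphic rigidity of tori has no symplectic counterpart.

**Corollary.** *For every even $m\ge44$, some finite group acts freely by symplectomorphisms on a linear symplectic torus $\mathbb T^m$ so that the action is topologically conjugate to an affine action, but is not smoothly conjugate to any affine action.*

The idea of Theorem 1 is as follows. A compactly supported diffeomorphism of $\mathbb R^n$ acts on the cosphere bundle, which is the standard neighborhood of a Legendrian sphere. The resulting contactomorphism can therefore be implanted along any Legendrian sphere. We use a family of loose Legendrian spheres with twisted framings. This multiplies the smoothing class by an element in the image of the $J$-homomorphism, as in Bredon's pairing [5]. The product we obtain vanishes in ordinary homotopy groups, but not in homotopy groups with $\mathbb Z/7$ coefficients. Adams periodicity was applied earlier to diffeomorphisms of discs by Crowley, Schick and Steimle [8].

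Sections 2 and 3 contain the proof of Theorem 1. Section 4 passes from contactomorphisms to symplectic fibrations, and Section 5 proves Theorems 2 and 3.

## 2. Preparatory work for the proof of Theorem 1

The space $Top/O$ is an infinite loop space under Whitney sum [4], with finite homotopy groups. Hence maps into it may be composed with stable maps. We retain only the $7$-primary components of the resulting groups.

### 2.1 The smoothing class

Let $K$ be a finite complex and $Y$ a manifold, with one-point compactification $Y^+$. Let $E\to K$ be a bundle with structure group $\operatorname{Diff}_c(Y)$, so that $E=K\times Y$ outside a compact set. By a *trivialization* of $E$ we mean a fiber preserving homeomorphism
$$t:E\times\mathbb R\to K\times Y\times\mathbb R$$
which is the identity over the complement of a compact subset of $Y$.

Through $t$, the vertical tangent bundles of the two sides become two vector bundle structures on one microbundle. They agree at infinity in $Y$, so their stable difference is a class
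$$s(E,t)\in[K_+\wedge Y^+,Top/O].$$
This is the usual invariant of smoothing theory [16, Essays IV, V]. For a smooth bundle over a manifold it is the class of the smoothing of the total space. The following properties follow from the definition.

1. The class is natural in $K$ and depends only on the isotopy class of $t$.
2. Suppose that $E$ and $t$ are extended by the identity along a family of open embeddings $e_k:Y\to Y'$, $k\in K$. Then the class is composed with the collapse $K_+\wedge Y'^+\to K_+\wedge Y^+$.
3. The class is additive for bundles and trivializations with disjoint supports.

**Lemma 1.** *If $Y=\mathbb R^m$, $m\geq2$, then a trivialization exists and is unique up to isotopy.*

*Proof.* By the Alexander trick, the group of homeomorphisms of a ball fixing its boundary is contractible. This gives existence, even without the factor $\mathbb R$.

Two trivializations differ by a family of homeomorphisms of $D^m\times\mathbb R$ fixing $\partial D^m\times\mathbb R$, for a sufficiently large disc $D^m$. The two-point compactification of $D^m\times\mathbb R$ is a ball, and these homeomorphisms extend to it, fixing its boundary. The Alexander trick applies again. $\square$

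In this case we write $s(E)$. For based $K$ we regard it as an element of $[K\wedge S^m,Top/O]$. For $K=S^1$ and $m\ge5$ it gives, up to sign, the isomorphism $\pi_0\operatorname{Diff}_c(\mathbb R^m)\cong\Theta_{m+1}$ of [7].

### 2.2 A product in mod 7 homotopy

The cokernel of $J$ has no $7$-torsion below degree $82$ [23]. In this range the $7$-primary part of $\Theta_k$ therefore lies in the cyclic group $bP_{k+1}$. It vanishes unless $k=4j-1$. The odd part of the order of $bP_{4j}$ is $2^{2j-1}-1$ times the numerator of $B_{2j}/4j$, where $B_{2j}$ is the Bernoulli number [15]. For $j=5,10,11$ this numerator is prime to $7$, and
$$2^9-1=7\cdot73,\qquad 2^{19}-1\equiv1\pmod 7,\qquad 2^{21}-1=7^2\cdot127\cdot337.$$
We obtain the following $7$-primary components.

**Table 1**

| $\pi_{23}^s$ | $\Theta_{19}$ | $\Theta_{43}$ | $\Theta_k$, $36\le k\le45$, $k\ne43$ |
|---|---|---|---|
| $\mathbb Z/7$ | $\mathbb Z/7$ | $\mathbb Z/49$ | $0$ |

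We use three further facts.

- The $J$-homomorphism $\pi_{23}(SO)\to\pi_{23}^s$ is onto the $7$-primary component [1].
- In the stable range there is an Adams map $A:P^{k+12}\to P^k$ inducing an isomorphism in $K$-theory, and $qA^2i$ generates that component [1].
- Away from $2$ there is an equivalence $G/Top\simeq BSO$. The map $\partial:\Omega(G/Top)\to Top/O$ sends $\pi_{4j}(G/Top)=\mathbb Z$ onto $bP_{4j}$ (see [19]).

**Lemma 2.** *Let $\sigma\in\Theta_{19}$ have order $7$, let $\tilde\sigma:P^{20}\to Top/O$ extend $\sigma$, and let $\alpha\in\pi^s_{23}$ have nonzero $7$-primary component. Then*
$$\tilde\sigma\circ(1\wedge\alpha)=\gamma\circ q\in[P^{43},Top/O]$$
*for a generator $\gamma$ of $\mathbb Z/49\subset\Theta_{43}$.*

*Proof.* By Table 1, composition with $q$ identifies $[P^{43},Top/O]$ with $\Theta_{43}/7=\mathbb Z/7$. We must show that the left side is nonzero.

Write $\alpha=k\cdot qA^2i$ with $k$ prime to $7$. The stable maps $1\wedge\alpha$ and $k\cdot iqA^2$ from $P^{43}$ to $P^{20}$ agree on the bottom cell. Hence
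$$1\wedge\alpha=k\cdot iqA^2+\zeta q,\qquad\zeta\in\pi^s_{43}(P^{20}).$$
The stable homotopy groups of $P^{20}$ are annihilated by $7$. Thus $\tilde\sigma\zeta$ is an element of $\mathbb Z/49$ annihilated by $7$. It is therefore divisible by $7$, and $\tilde\sigma\zeta q=0$.

It remains to show that $\tilde\sigma\, iqA^2=\sigma qA^2$ is nonzero. Write $\sigma=\partial\ell$ with $\ell\in\pi_{20}(G/Top)$ not divisible by $7$. Then $\ell q$ generates $[P^{19},\Omega(G/Top)]=\mathbb Z/7$. At the prime $7$, maps from these Moore spaces into $\Omega(G/Top)$ are computed by real $K$-theory, on which $A$ is an isomorphism. Consequently $\ell qA^2=\ell'q$, where $\ell'\in\pi_{44}(G/Top)$ is not divisible by $7$. So $\sigma qA^2=(\partial\ell')q$, and $\partial\ell'$ generates $\mathbb Z/49$. $\square$

### 2.3 Cosphere bundles

Consider $S^*\mathbb R^n=\mathbb R^n\times S^{n-1}$, with coordinates $(x,p)$ and contact form $p\,dx$. The classical hodograph map
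$$(x,p)\mapsto\bigl(p,\ x-\langle x,p\rangle p,\ \langle x,p\rangle\bigr)$$
is a contactomorphism onto $J^1S^{n-1}$. It takes $\{0\}\times S^{n-1}$ to the zero section.

The cotangent lift is a homomorphism from $\operatorname{Diff}_c(\mathbb R^n)$ to the group of compactly supported contactomorphisms of $S^*\mathbb R^n$. Thus a bundle $Q\to K$ with group $\operatorname{Diff}_c(\mathbb R^n)$ has an associated contact bundle $S^*Q$. Let $\pi:K_+\wedge(S^*\mathbb R^n)^+\to K_+\wedge S^n$ be induced by the projection.

**Lemma 3.** *The bundle $S^*Q$ has a trivialization $t$ with $s(S^*Q,t)=2\,s(Q)\circ\pi$.*

*Proof.* Choose a fiber preserving homeomorphism $a:Q\to K\times\mathbb R^n$ equal to the identity outside a compact set. Let $V\to Q$ be the vertical tangent bundle. Then $a$ trivializes $V$ as a microbundle, and this trivialization represents $s(Q)$. By the relative form of Kister's theorem [17], it is realized by an isomorphism $b:V\to Q\times\mathbb R^n$ of topological $\mathbb R^n$-bundles with zero section, which is the identity over the complement of a compact set.

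Together, $a$ and $b$ give a homeomorphism $V\to K\times\mathbb R^n\times\mathbb R^n$ over $K$. A fiberwise metric, Euclidean at infinity, identifies $S^*Q\times\mathbb R$ with the complement of the zero section in $V$. Let $t$ be the restriction of our homeomorphism to this complement.

The difference class of $t$ is then the restriction of a difference class defined on all of $V$. The latter can be computed on the zero section. There the vertical tangent microbundle of $V\to K$ is naturally the sum of the vertical tangent microbundle of $Q$ and the bundle $V$ itself [21, §5]. The first summand is trivialized by $a$ and the second by $b$. Each contributes $s(Q)$. $\square$

### 2.4 A family of Legendrian spheres

A *formal Legendrian embedding* is a smooth embedding together with a homotopy, through monomorphisms, from its differential to a Legendrian monomorphism. We need Murphy's parametric $h$-principle [22]:

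> In a contact manifold of dimension at least $5$, consider a family of formal Legendrian embeddings parametrized by a disc. Assume that it has a fixed loose chart and is genuinely Legendrian on the boundary of the disc. Then it is homotopic, through formal families and relative to the boundary, to a family of Legendrian embeddings.

Put $N_\varepsilon=\{|x|<\varepsilon\}\times S^{17}\subset S^*\mathbb R^{18}$. A family of embeddings $e_z:N_\varepsilon\to\mathbb R^{35}$, $z\in S^6$, gives a collapse map
$$c:S^6_+\wedge S^{35}\to N_\varepsilon^+\to S^{18}.$$
Stably $S^6_+\wedge S^{35}=S^{35}\vee S^{41}$. Let $c_1\in\pi^s_{23}$ be the component of $c$ on the second summand.

**Lemma 4.** *For small $\varepsilon$ there is a family of contact embeddings $e_z:N_\varepsilon\to\mathbb R^{35}$, $z\in S^6$, for which $c_1$ has nonzero $7$-primary component.*

*Proof.* Let $V_{35,17}=SO(35)/SO(18)$ be the Stiefel manifold. It fibers over $SO(35)/SO(19)$ with fiber $S^{18}$, and the base is $38$-connected away from $2$. Since $\pi_{23}(S^{18})=0$, the group $\pi_{23}(V_{35,17})$ is a finite $2$-group. Hence there is an element $u\in\pi_{23}(U(17))=\mathbb Z$, equal to a power of $2$, whose image in $\pi_{23}(V_{35,17})$ is zero.

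Trivialize the contact distribution of $\mathbb R^{35}$ as $\mathbb C^{17}$. Take a loose Legendrian embedding $\iota:S^{17}\to\mathbb R^{35}$ and a disc $D\subset S^{17}$ away from its loose chart. Represent $u$ by a map $D^6\times S^{17}\to U(17)$ equal to $1$ outside the interior of $D^6\times D$.

By the choice of $u$, the Legendrian monomorphisms $u(z,\cdot)\,d\iota$ are homotopic to $d\iota$ through monomorphisms, with support in $D^6\times D$. This is a family of formal Legendrian embeddings with a fixed loose chart, constant and genuine over $\partial D^6$. Murphy's theorem gives Legendrian embeddings $\iota_z$, $z\in S^6$, whose complexified differentials form a family homotopic to $u\cdot(d\iota\otimes\mathbb C)$.

By the Legendrian neighborhood theorem [12], applied with parameters, and by 2.3, the $\iota_z$ extend to contact embeddings $e_z$ of $N_\varepsilon$. Along $\{0\}\times S^{17}$, the family $de_z$ is homotopic to $(d\iota_z\otimes\mathbb C)\oplus1$.

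The class $c_1$ is the bordism class of $c^{-1}(0)=S^6\times S^{17}$, framed by $de_z$ and the bounding framing of $S^6$. For a constant family this framed manifold bounds. Our framing differs from that one by the realification $ru$ of $u$ on the top cell, so $c_1=\pm J(ru)$. The map $r:\pi_{23}(U)\to\pi_{23}(SO)$ is an isomorphism away from $2$, and the lemma follows. $\square$

## 3. Proof of Theorem 1

Let $\mathcal C$ be the group of compactly supported contactomorphisms of $\mathbb R^{35}$.

We first note that $B\mathcal C$ is an $H$-space. Write the contact form as $dw-y\,dx$. An increasing embedding $\varphi:\mathbb R\to\mathbb R$ gives a contact embedding
$$(x,y,w)\mapsto(x,\varphi'(w)y,\varphi(w)),$$
which is isotopic to the identity through contact embeddings. Two choices of $\varphi$ with disjoint images give a homomorphism $\mathcal C\times\mathcal C\to\mathcal C$, and so a multiplication on $B\mathcal C$ with a homotopy unit. Since $B\mathcal C$ is connected, every bundle over a finite complex has an inverse for this sum. By properties 2 and 3 in 2.1, the smoothing class is additive.

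Choose $\sigma\in\Theta_{19}\cong\pi_1B\operatorname{Diff}_c(\mathbb R^{18})$ of order $7$. The corresponding bundle over $S^1$ extends to a bundle $Q\to P^2$. Its smoothing class
$$\tilde\sigma=s(Q)\in[P^{20},Top/O]$$
restricts to $\pm\sigma$ on the bottom cell. After conjugating by a dilation of $\mathbb R^{18}$, we may assume that the transition functions of $S^*Q$ and the trivialization of Lemma 3 are supported in $N_\varepsilon$.

Pull $S^*Q$ back to $S^6\times P^2$ and extend it by the identity along the embeddings $e_z$ of Lemma 4. We get a $\mathcal C$-bundle $E\to S^6\times P^2$. By Lemmas 1 and 3 and property 2, its smoothing class is the composite
$$P^2_+\wedge S^6_+\wedge S^{35}\xrightarrow{\ 1\wedge c\ }P^2_+\wedge S^{18}\longrightarrow P^{20}\xrightarrow{\ 2\tilde\sigma\ }Top/O.\tag{1}$$

The bundle $E$ is trivial over $S^6\times\{*\}$. Add to $E$ the pullback of an inverse of its restriction to $\{*\}\times P^2$. The sum is trivial over $S^6\vee P^2$, so it is pulled back from a $\mathcal C$-bundle $E'$ over $S^6\wedge P^2=P^8$.

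On smoothing classes, this operation removes from (1) the contribution of the summand $S^{35}$ of $S^6_+\wedge S^{35}$. Since $S^6\wedge P^2$ is a stable summand of $S^6\times P^2$, we conclude that
$$s(E')=\pm2\,\tilde\sigma\circ(1\wedge c_1)\in[P^{43},Top/O].$$
By Lemmas 2 and 4 this class has the required form. $\square$

## 4. Symplectic fibrations and smooth rigidity

Identify the standard contact $\mathbb R^{35}$ with the complement of a point in $S^{35}$ [12]. Each $g\in\mathcal C$ is then a contactomorphism of $S^{35}$. It lifts to a homogeneous symplectomorphism $\hat g$ of $\mathbb R^{36}\setminus\{0\}$.

Let $B$ be a closed connected manifold and $b\mapsto g_b$ a family in the identity component of $\mathcal C$. After a homotopy we may take the family to be smooth. Fix a Darboux ball of radius $3\rho$ around $0\in\mathbb T^{36}$. Define $X_g$ by gluing
$$B\times(\mathbb T^{36}\setminus\{0\})\qquad\text{and}\qquad\{(b,v)\in B\times\mathbb R^{36}:\ v=0\text{ or }|\hat g_b(v)|<\rho\}$$
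by the map $(b,v)\mapsto(b,\hat g_b(v))$, $v\ne0$. Let $E_g$ be the $\mathbb R^{35}$-bundle over the suspension $\Sigma(B_+)$ with clutching function $g$.

**Proposition 1.**

*(i) The projection $p:X_g\to B$ is a symplectic fibration with fiber $(\mathbb T^{36},\omega_0)$.*

*(ii) There is a fiber preserving homeomorphism $X_g\to B\times\mathbb T^{36}$ for which the class of the smoothing is, up to sign,*
$$B\times\mathbb T^{36}\longrightarrow B_+\wedge S^{36}\xrightarrow{\ s(E_g)\ }Top/O.$$
*Here the first map comes from a map $\mathbb T^{36}\to S^{36}$ of degree one.*

*(iii) If $B$ has a symplectic form $\omega_B$, then $X_g$ is symplectic. If, moreover, $g$ becomes null-homotopic on a finite cover $\tilde B$, then the form can be chosen so that the induced cover of $X_g$ is symplectomorphic to $(\tilde B\times\mathbb T^{36},\ \lambda\omega_{\tilde B}+\omega_0)$ for some $\lambda>0$.*

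*Proof.* (i) The gluing preserves the standard forms on the fibers, so the fibers carry a smooth family of symplectic forms. The projection of the first piece to $\mathbb T^{36}$ extends continuously to $X_g$. The pullback $a\in H^2(X_g;\mathbb R)$ of $[\omega_0]$ restricts to the class of the form on every fiber. By Moser's theorem the bundle is symplectically locally trivial. Each $g_b$ is isotopic to the identity, so the same theorem shows that the fiber is standard.

(ii) The maps $\hat g_b$ are isotopic, by radial rescaling, to the cones $v\mapsto|v|\,g_b(v/|v|)$. Hence $X_g$ is obtained smoothly by cutting $B\times\mathbb T^{36}$ along $B\times S^{35}$ and regluing by $g$. Equivalently, in a spherical shell one replaces $B\times[\rho,2\rho]\times\mathbb R^{35}$ by the pullback of $E_g$. An Alexander trivialization of $E_g$, extended by the identity, is the required homeomorphism. Its class is $s(E_g)$ composed with the collapse of $\mathbb T^{36}$ onto the open cell $(\rho,2\rho)\times\mathbb R^{35}$.

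(iii) Thurston's construction [20, Theorem 6.3] gives a closed form $\eta$ in the class $a$ which restricts to the given forms on the fibers. For any such $\eta$, the form $\eta+\lambda p^*\omega_B$ is symplectic when $\lambda$ is large.

For the last assertion, a null-homotopy gives a bundle over $\tilde B\times[0,1]$, to which we apply the same construction. Over $0$, join the resulting closed form linearly to the lift of $\eta$. Over $1$, join it linearly to $\omega_0$. We obtain a compact path of cohomologous closed forms, all nondegenerate on the fibers. For one sufficiently large $\lambda$, adding the pullback of $\lambda\omega_{\tilde B}$ makes all of them symplectic. Moser's theorem completes the proof. $\square$

To pass from concordance to diffeomorphism we use an argument of Farrell and Jones [11].

**Lemma 5.** *Let $M$ be a closed nilmanifold or a closed flat manifold of dimension at least $5$. Let $h:X\to M$ be a homeomorphism from a smooth manifold, with nonzero class in $[M,Top/O]$. Then $X$ is not diffeomorphic to $M$.*

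*Proof.* Suppose that $d:M\to X$ is a diffeomorphism. By the theorems of Malcev and Bieberbach, every automorphism of $\pi_1M$ is induced by an affine diffeomorphism. We may therefore assume that $hd$ is homotopic to the identity.

By Farrell and Hsiang [10], a homotopy equivalence of $M\times[0,1]$ which is a homeomorphism on the boundary is homotopic, relative to the boundary, to a homeomorphism. Thus $hd$ is topologically pseudo-isotopic to the identity. The pseudo-isotopy carries the product smoothing of $M\times[0,1]$ to a concordance between the standard smoothing and $(X,h)$. Concordance classes are classified by $[M,Top/O]$ [16, Essay IV], so the class of $(X,h)$ is zero. This is a contradiction. $\square$

## 5. Proofs of Theorems 2 and 3

### Proof of Theorem 2

By Poincaré duality, $H^7(B;\mathbb Z)$ has a summand $\mathbb Z/7$. Let $\tau$ generate it, and write $\tau$ as the Bockstein of a class in $H^6(B;\mathbb Z/7)$. The space $P^7$ is $5$-connected, with $\pi_6=\mathbb Z/7$ and $\pi_7=\pi_8=0$. Therefore
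$$[K,P^7]\cong H^6(K;\mathbb Z/7)\qquad\text{for }\dim K\le8.\tag{2}$$
In particular there is a map $\beta:B\to P^7$ such that $q\beta$ pulls the generator of $H^7(S^7)$ back to $\pm\tau$.

Compose $\beta$ with the based clutching function $P^7\to\mathcal C$ of the bundle of Theorem 1. Call the result $g$, and put $X=X_g$. By Proposition 1, it only remains to show that the class of the smoothing is nonzero.

The top cell of $\mathbb T^{36}$ splits off stably, so $[B_+\wedge S^{36},Top/O]$ injects into $[B\times\mathbb T^{36},Top/O]$. The complex $B_+\wedge S^{36}$ has cells in dimensions $36$ to $44$. Table 1 and obstruction theory give, at the prime $7$,
$$[B_+\wedge S^{36},Top/O]\cong H^7(B;\mathbb Z/49).$$
By Theorem 1, $s(E_g)$ corresponds to a unit multiple of the reduction of $\tau$ modulo $49$. This is nonzero, because $\tau$ generates a direct summand of order $7$. $\square$

### Proof of Theorem 3

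First let $m=44$.

(i) Let $H$ be the circle bundle over $\mathbb T^2$ with Euler number $7$. Then $H\times S^1$ is a Kodaira–Thurston manifold, so $B=H\times S^1\times\mathbb T^4$ is a symplectic nilmanifold of dimension $8$. We have $H_1(B;\mathbb Z)=\mathbb Z^7\oplus\mathbb Z/7$. Theorem 2 gives a symplectic manifold homeomorphic to the nilmanifold $B\times\mathbb T^{36}$. By Lemma 5 the two are not diffeomorphic.

(ii) Let $\zeta=e^{2\pi i/7}$. Embed $\mathbb Z[\zeta]$ as a lattice in $\mathbb C^3$ by $\zeta\mapsto(\zeta,\zeta^2,\zeta^3)$. Let $B$ be the quotient of $(\mathbb C^3/\mathbb Z[\zeta])\times(\mathbb C/\mathbb Z[i])$ by the free action of $\mathbb Z/7$ generated by
$$(z_1,z_2,z_3,w)\mapsto(\zeta z_1,\zeta^2z_2,\zeta^3z_3,w+\tfrac17).$$
This is a flat Kähler manifold of real dimension $8$, and
$$H_1(B;\mathbb Z)=\mathbb Z^2\oplus\mathbb Z[\zeta]/(1-\zeta)=\mathbb Z^2\oplus\mathbb Z/7.$$
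Theorem 2 and Lemma 5 give a symplectic manifold $X$ which is homeomorphic, but not diffeomorphic, to $M=B\times\mathbb T^{36}$.

Let $\Lambda\subset\pi_1B$ be the lattice of translations, and let $\tilde B\cong\mathbb T^8$ be the regular cover corresponding to $7\Lambda$. The covering $\mathbb R^8/7\Lambda\to\mathbb R^8/\Lambda$ induces zero on $H^6(\,\cdot\,;\mathbb Z/7)$. By (2), the map $\beta$, and hence $g$, becomes null-homotopic on $\tilde B$. By Proposition 1(iii), the symplectic form on $X$ can be chosen so that the corresponding cover is a linear symplectic torus.

Suppose that $X$ had a Kähler structure. Its torus cover would then be biholomorphic to a complex torus [2], on which the deck transformations are holomorphic and hence affine. So $X$ would be a flat manifold with the same fundamental group as $M$. By Bieberbach's theorem it would be diffeomorphic to $M$, a contradiction.

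For $m>44$, multiply these examples by the standard $\mathbb T^{m-44}$. The class of the smoothing is pulled back by a projection which has a section, so it remains nonzero. The preceding arguments apply unchanged. $\square$

### Proof of the Corollary

Take the deck action on the cover in Theorem 3(ii). The homeomorphism from $X$ to the flat manifold $M$ lifts to a conjugacy with an affine action. A smooth conjugacy with any affine action would make $X$ a flat manifold, hence diffeomorphic to $M$. $\square$

**Remark.** Torsion in the base is needed because our family of contactomorphisms is parametrized by $P^7$ and not by a sphere. If its restriction to $S^6$ were null-homotopic in $\mathcal C$, the family would factor through $S^7$. The proof of Theorem 2, with $B=\mathbb T^8$, would then give a symplectic exotic torus of dimension $44$. We have not determined this element of $\pi_6\mathcal C$.

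## References

[1] J. F. Adams, *On the groups J(X). IV*, Topology 5 (1966), 21–71.

[2] O. Baues, V. Cortés, *Aspherical Kähler manifolds with solvable fundamental group*, Geom. Dedicata 122 (2006), 215–229.

[3] C. Benson, C. Gordon, *Kähler and symplectic structures on nilmanifolds*, Topology 27 (1988), 513–518.

[4] J. M. Boardman, R. M. Vogt, *Homotopy Invariant Algebraic Structures on Topological Spaces*, Lecture Notes in Math. 347, Springer, 1973.

[5] G. E. Bredon, *A $\pi_*$-module structure for $\Theta_*$ and applications to transformation groups*, Ann. of Math. 86 (1967), 434–448.

[6] R. Casals, A. Keating, I. Smith, *Symplectomorphisms of exotic discs*, J. Éc. polytech. Math. 5 (2018), 289–316.

[7] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970), 5–173.

[8] D. Crowley, T. Schick, W. Steimle, *The Gromoll filtration, Toda brackets and positive scalar curvature*, J. Topol. 11 (2018), 1077–1111.

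[9] G. Dimitroglou Rizell, J. D. Evans, *Exotic spheres and the topology of symplectomorphism groups*, J. Topol. 8 (2015), 586–602.

[10] F. T. Farrell, W. C. Hsiang, *Topological characterization of flat and almost flat Riemannian manifolds $M^n$ ($n\ne3,4$)*, Amer. J. Math. 105 (1983), 641–672.

[11] F. T. Farrell, L. E. Jones, *Negatively curved manifolds with exotic smooth structures*, J. Amer. Math. Soc. 2 (1989), 899–908.

[12] H. Geiges, *An Introduction to Contact Topology*, Cambridge Univ. Press, 2008.

[13] B. Hajduk, A. Tralle, *Diffeomorphisms and almost complex structures on tori*, arXiv:math/0311412.

[14] B. Hajduk, A. Tralle, *Exotic smooth structures and symplectic forms on closed manifolds*, arXiv:math/0612586.

[15] M. Kervaire, J. Milnor, *Groups of homotopy spheres. I*, Ann. of Math. 77 (1963), 504–537.

[16] R. Kirby, L. Siebenmann, *Foundational Essays on Topological Manifolds, Smoothings, and Triangulations*, Ann. of Math. Studies 88, Princeton Univ. Press, 1977.

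[17] J. M. Kister, *Microbundles are fibre bundles*, Ann. of Math. 80 (1964), 190–199.

[18] H. Lou, S. Zhang, *Infinitely many nonisotopic symplectic forms on the four-torus*, arXiv:2612.10462.

[19] I. Madsen, R. J. Milgram, *The Classifying Spaces for Surgery and Cobordism of Manifolds*, Ann. of Math. Studies 92, Princeton Univ. Press, 1979.

[20] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 2nd ed., Oxford Univ. Press, 1998.

[21] J. Milnor, *Microbundles. I*, Topology 3, suppl. 1 (1964), 53–80.

[22] E. Murphy, *Loose Legendrian embeddings in high dimensional contact manifolds*, arXiv:1201.2245.

[23] D. C. Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres*, Academic Press, 1986.
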